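\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}

\begin{document}

\title{Fourier transform of corrugated convex bodies\\ and the logarithm in Beck's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
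\maketitle

\begin{abstract}
\noindent
We study how well an infinite point set of $\R^d$ can reproduce the volumes of all translated, rotated and dilated copies of a convex body. For copies of size $t$, the optimal error has order $t^{(d-1)/2}$ in mean square, whereas random constructions lose a factor $\sqrt{\log t}$ in the supremum norm. We prove that this loss cannot be avoided, up to a power of $\log\log t$. In every dimension $d\geq3$ there is a $\mathcal C^\infty$ strictly convex body on which every point set makes errors of size $t^{(d-1)/2}(\log t)^{1/2-o(1)}$, and the same is true for the typical convex body in the sense of Baire. We also show that, for each convex body, one point set attains the bound $t^{(d-1)/2}\sqrt{\log t}$ at all scales and positions.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the difference between the mean and the maximal error in the theory of irregularities of distribution. The model case is the circle problem. The number of integer points in a disc of radius $t$ differs from its area by about $t^{1/2}$ in mean square, but Hardy~\cite{Har16} found radii where the error is larger by a factor $(\log t)^{1/4}$. Erd\H os~\cite{Erd64} asked how large the error must be when the lattice is replaced by an arbitrary set of points and the disc is allowed to move.

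The mean square side of this question is well understood. After the work of Schmidt~\cite{Sch69} on balls, Beck~\cite{Beck87} proved that no point set does better than the square root of the surface area on the similar copies of a convex body. Montgomery~\cite[Ch.~6]{Mon94} obtained related planar estimates, and Beck and Chen~\cite{BC90} showed that the order is attained. Beretti and Gennaioli~\cite{BG24} extended both bounds to bounded {\rm BV} functions, by means of a weighted Plancherel identity that detects the jump set.

The maximal error is much less clear. The general upper bound comes from jittered sampling, that is, from placing one random point in each cell of a grid, and it exceeds the mean square order by the square root of a logarithm (see \cite{Beck87,BC87}). For finite point sets, this factor was removed for half-spaces by Matou\v sek~\cite{Mat95}, and for rotated rectangles by Smirnov~\cite{Smi26}. For balls, its necessity is recorded as open in \cite{BEGLM26}. It is known to be necessary in the analogous two-colouring bound for some abstract set systems \cite{Mat97,ARS99}. Here we show that it is necessary in the setting of Erd\H os, for smooth and for typical convex bodies in dimension at least three.

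Throughout, $d\geq2$, and a convex body is a compact convex subset of $\R^d$ with non-empty interior. A \emph{copy of $\Omega$ of ratio $t$} is a set $\tau+t\rho\Omega$, with $\tau\in\R^d$ and $\rho\in{\rm SO}(d)$. Point sets are locally finite, and repeated points are allowed. The discrepancy of a point set $\PP$ on a set $K$ is
\[
\D(K;\PP)=\#(\PP\cap K)-|K|.
\]
We measure each error against the mean square order at its own scale.

\begin{defn}[Normalized maximal discrepancy]
For a convex body $\Omega$, a point set $\PP$ and $r\geq1$, we set
\[
\D_\infty(\Omega;\PP,r)=\sup\big\{t^{-(d-1)/2}\,|\D(K;\PP)|\,\colon\,K\text{ is a copy of }\Omega\text{ of ratio }t\in[1,r]\big\}.
\]
\end{defn}

By Beck's theorem, this quantity is bounded below by a positive constant for large $r$. Our first result bounds it from above.

\begin{teo}\label{Upper}
For every convex body $\Omega\subset\R^d$, there are a point set $\PP$ and a constant $C$ such that
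\[
\D_\infty(\Omega;\PP,r)\leq C\sqrt{\log r}\qquad\forall r\geq2.
\]
\end{teo}

For a single value of $r$ this is the classical estimate. The point of the statement is that one set serves all scales and all positions, which we obtain by conditioning the jittered sample at each dyadic scale. The main result of the paper is that the exponent $1/2$ cannot be lowered.

\begin{teo}\label{Lower}
Let $d\geq3$. There are a convex body $\Omega\subset\R^d$ with $\mathcal C^\infty$ boundary, whose Gauss curvature is positive except at one point, and a constant $c>0$, such that for all large $r$
\begin{equation}\label{eq:lower}
\inf_{\PP}\D_\infty(\Omega;\PP,r)\geq c\,\frac{\sqrt{\log r}}{(\log\log r)^{3d/2}}.
\end{equation}
\end{teo}

Although this body is built for the purpose, its behaviour is the typical one. We give the space of convex bodies the Hausdorff metric, which makes it a Baire space.

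\begin{cor}\label{Typical}
Let $d\geq3$. For the body of Theorem~\ref{Lower}, and for all $\Omega$ in a residual set of convex bodies of $\R^d$, the following are equivalent for a real number $a$.
\begin{enumerate}
\item Some point set $\PP$ satisfies $\D(K;\PP)=O\big(t^{(d-1)/2}(\log t)^a\big)$ uniformly over the copies $K$ of $\Omega$ of ratio $t\geq2$.
\item $a\geq1/2$.
\end{enumerate}
\end{cor}

Since the point set in \eqref{eq:lower} may depend on $r$, the theorem also applies to finite subsets of the torus, with the periodized discrepancy used in \cite{BG24}.

\begin{cor}\label{Torus}
Let $\Omega$ be as in Theorem~\ref{Lower} and let $N$ be large. For every set of $N$ points $\PP_N\subset\T^d$, there is a copy $K$ of $\Omega$ of some ratio $\delta\in[N^{-1/d},1]$ such that
\[
\Big|\#\big((\PP_N+\Z^d)\cap K\big)-N|K|\Big|\geq c\,(N\delta^d)^{\frac12-\frac1{2d}}\frac{\sqrt{\log N}}{(\log\log N)^{3d/2}}.
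\]
\end{cor}

Let us say what is not proved. The ratio $\delta$ above may be small, so we do not obtain the lower bound with $N$ in place of $N\delta^d$. Our method also says nothing about the ball, since it needs a flat point, and it does not cover the plane.

The idea of the proof is the following. Near its flat point, the boundary of $\Omega$ contains pieces of very flat paraboloids, and on one of these we place many small patches with a sinusoidal corrugation. Sliding the body along the paraboloid changes the phase of each corrugation, at a speed fixed by its orientation. We choose the orientations so that the phases behave like independent variables in the moments of order up to $(\log r)^{1-o(1)}$. This produces a Gaussian large deviation, provided that the contributions of a few patches do not dominate all the others. To exclude this for an arbitrary point set, we put a magnified copy of a single patch on a second paraboloid. After shrinking the body, that copy can be laid over any one of the small patches, so the assumed discrepancy bound limits the contribution of each of them.

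In Section~\ref{Points}, we attach a spectral measure to a point set and prove a moment inequality for exponential sums. In Section~\ref{Sets}, we construct the body and isolate its patches on the Fourier side. Section~\ref{Discrepancy} contains the proofs of the results above, and the appendix contains an elementary decay estimate.

\section{Fourier analysis of point sets}\label{Points}

We write $n=d-1$ and $\ee(s)=e^{2\pi is}$, and $B_R$ is the ball of radius $R$ about the origin. The Fourier transform is $\hat f(\zeta)=\int f(z)\ee(-\zeta\cdot z)\de z$, and $\check f$ is its inverse. The letters $c$ and $C$ denote positive constants that may depend on $\Omega$. To a point set $\PP$ we associate the signed measure $\nu=\sum_{z\in\PP}\delta_z-\mathcal L^d$, where $\mathcal L^d$ is the Lebesgue measure.

\begin{defn}[Balanced set]
Let $\psi\geq1$. A point set is \emph{$(\Omega,r,\psi)$-balanced} if, for every copy $K$ of $\Omega$ of ratio $t\in[1,r]$, we have $|\nu(K+\tau)|\leq\psi t^{n/2}$ for almost every $\tau\in\R^d$. Equivalently,
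\begin{equation}\label{eq:balanced}
\Big|\int f*\one_K\de\nu\Big|\leq\psi\,t^{n/2}\|f\|_{L^1}\qquad\forall f\in\mathcal C_c(\R^d).
\end{equation}
\end{defn}

\begin{rem}\label{Compact}
If $\D_\infty(\Omega;\PP,r)\leq\psi$, then $\PP$ is $(\Omega,r,\psi)$-balanced. Taking $t=1$, we see that a balanced set has at most $C\psi$ points in each unit ball, so \eqref{eq:balanced} extends to Schwartz functions. Moreover, \eqref{eq:balanced} passes to vague limits. Hence the counting measures of the $(\Omega,r,\psi)$-balanced sets form a compact set. For the same reason, if $\Omega_k\to\Omega$ and there is an $(\Omega_k,r,\psi)$-balanced set for each $k$, then there is an $(\Omega,r,\psi)$-balanced set.
\end{rem}

The next proposition contains all that we use about point sets. The lower bound in (iii) is a stationary form of the argument of Cassels~\cite{Cas56} and Montgomery~\cite{Mon94}.

\begin{prop}\label{Spectral}
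Let $L$ be large, $r\geq L$ and $1\leq\psi\leq\sqrt L$, and suppose that an $(\Omega,r,\psi)$-balanced set exists. Then there are a probability $\mathbb P$, a rotation invariant measure $\sigma$ on $\R^d$, and a linear isometry $X\colon L^2(\sigma)\to L^2(\mathbb P)$ with the following properties.
\begin{enumerate}
\item[(i)] The law of $X(A)$ does not change when $A(\zeta)$ is replaced by $\ee(\tau\cdot\zeta)A(\rho\zeta)$, for $\tau\in\R^d$ and $\rho\in{\rm SO}(d)$.
\item[(ii)] If $m\in\mathcal C_c^\infty(\R^d)$ and $K$ is a copy of $\Omega$ of ratio $t\in[1,r]$, then $|X(m\widehat\one_K)|\leq\psi t^{n/2}\|\check m\|_{L^1}$ almost surely.
\item[(iii)] For a dimensional constant $R$ and some $\lambda\in[L^{-2},R]$, we have
\[
\sigma(B_{4R})\leq CL\qquad\text{and}\qquad\sigma(\{\lambda\leq|\zeta|\leq2\lambda\})\geq c/\log L.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Move a balanced set by a uniformly random rotation and a uniformly random translation in $B_T$. By Remark~\ref{Compact}, the resulting laws have a weak limit along some sequence $T\to+\infty$. This limit $\mathbb P$ is carried by balanced sets and is invariant under rigid motions. By the Bochner--Schwartz theorem, there is a positive tempered measure $\sigma$ such that
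\[
\E\Big|\int f\de\nu\Big|^2=\int|\hat f|^2\de\sigma
\]
for all Schwartz functions $f$, and $\sigma$ is rotation invariant. We put $X(\hat f)=\int f\de\nu$ and extend $X$ by density. Then (i) follows from the invariance of $\mathbb P$, and (ii) from \eqref{eq:balanced}.

The bound on the number of points in a unit ball gives $\sigma(B_{4R})\leq C\psi^2$ for any fixed $R$. Next, fix a Schwartz function $f\geq0$ with $\int f=1$, $\int f^2\geq2$, and $\hat f$ supported in some ball $B_R$. If $\theta$ is the expected number of points per unit volume, then
\[
\sigma(B_R)\geq\E\Big(\sum_{z\in\PP}f(z)-1\Big)^2\geq\E\sum_{z\in\PP}\big(f(z)^2-2f(z)\big)+1=\theta\Big(\int f^2-2\Big)+1\geq1.
\]
On the other hand, $|\widehat\one_{L\Omega}|\geq cL^d$ on $B_{L^{-2}}$, so (ii) gives $\sigma(B_{L^{-2}})\leq C\psi^2L^{n-2d}\leq1/2$. The rest of $B_R$ is covered by $O(\log L)$ dyadic shells, and one of them satisfies (iii).
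\end{proof}

The gain over the mean square will come from the following inequality. Computing moments on sets with no short additive relations is a classical device, for which we refer to Rudin~\cite{Rud60}.

\begin{lemma}\label{Moments}
Let $L,M,p$ be positive integers, and let $q>(3LM)^{2p}$ be a prime. There are $b_1,\dots,b_M\in\{0,\dots,q-1\}$ such that, for all trigonometric polynomials $F_\mu(s)=\sum_{|k|\leq L}Y_{\mu,k}\ee(-ks)$ and all $B>0$,
\[
\sum_{\mu=1}^M\min(|Y_{\mu,1}|,B)^2\leq pB^2+\frac3p\max_{0\leq l<q}\Big|\sum_{\mu=1}^MF_\mu(lb_\mu/q)\Big|^2.
\]
\end{lemma}

\begin{proof}
For $\theta\in\T^M$, let $F(\theta)=\sum_\mu F_\mu(\theta_\mu)$. The frequencies of $|F|^{2p}$ lie in a fixed subset of $\Z^M$ with at most $(3LM)^{2p}$ elements, whose entries have size at most $2pL<q$. Each non-zero element is orthogonal modulo $q$ to a fraction $1/q$ of all the vectors $b$. Hence some $b$ is orthogonal to none of them, and for this choice
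\[
\frac1q\sum_{l=0}^{q-1}|F(lb/q)|^{2p}=\int_{\T^M}|F|^{2p}\de\theta\geq\int_{\T^M}\Big|\sum_\mu Y_{\mu,1}\ee(-\theta_\mu)\Big|^{2p}\de\theta.
\]
The inequality holds because the last sum equals $\int_0^1F(\theta+(s,\dots,s))\ee(s)\de s$.

Put $z_\mu=\min(|Y_{\mu,1}|,B)$. On expanding the last integral, all the surviving terms are non-negative. Keeping those with distinct indices, we bound it from below by
\[
p!\sum_{\mu_1,\dots,\mu_p\text{ distinct}}z_{\mu_1}^2\cdots z_{\mu_p}^2\geq p!\Big(\sum_\mu z_\mu^2-pB^2\Big)_+^p.
\]
Since $p!\geq(p/3)^p$, the lemma follows.
\end{proof}

\section{Fourier transform of corrugated sets}\label{Sets}

From now on $d\geq3$, except in the proof of Theorem~\ref{Upper}. Points are written $(x,y)\in\R^n\times\R$, frequencies are written $\zeta=(\xi,\eta)$, and $\mathbf u=(1,0,\dots,0)\in\R^n$.

The body has one \emph{level} for each integer $j\geq j_0$, where $j_0$ is a large dimensional constant. At level $j$ we set $L=2^j$, choose a prime $q\in[e^{L/j},2e^{L/j}]$, and put
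\begin{equation}\label{eq:parameters}
r=e^L,\qquad\ell=\frac r{j^3L},\qquad V=\frac{q^3}\ell,\qquad\kappa=\frac{q^7}{\ell^2},\qquad M=L^n,\qquad p=\Big\lfloor\frac L{2dj^2}\Big\rfloor.
\end{equation}
As $j\to+\infty$, we have $L=q^{o(1)}$ and $q=r^{o(1)}$. In particular,
\begin{equation}\label{eq:sizes}
rV\leq q^4\qquad\text{and}\qquad\kappa r^2\leq q^8.
\end{equation}
Since $(3LM)^{2p}<e^{2pdj}\leq q$, Lemma~\ref{Moments} provides integers $b_1,\dots,b_M$, and we define
\[
v_\mu=V\Big(b_\mu/q,\sqrt{1-b_\mu^2/q^2},0,\dots,0\Big)\in\R^n.
\]
These vectors all have length $V$; this is where $d\geq3$ is needed. Fix a non-zero smooth radial function $\chi\colon\R^n\to[0,1]$ supported in the open unit ball. A \emph{patch} is a translate of
\[
\phi_v(x)=\chi(x/\ell)\sin(2\pi v\cdot x),\qquad|v|=V.
\]

Level $j$ occupies the two annuli $\mathcal A_i=\{\frac1{2i+1}\leq|x|\leq\frac1{2i}\}$ with $i=2j$ and $i=2j+1$. Let $s_i$ be the middle radius of $\mathcal A_i$, so that $\mathcal A_i$ contains the cube $Q_i=s_i\mathbf u+[-j^{-3},j^{-3}]^n$. Divide $rQ_{2j}$ into $M$ cubes of side $2\ell$, with centres $x_1,\dots,x_M$. We set
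\begin{align*}
t_{2j}&=r,&\Phi_{2j}(x)&=\sum_{\mu=1}^M\phi_{v_\mu}(x-x_\mu),\\
t_{2j+1}&=r/L,&\Phi_{2j+1}(x)&=\phi_{V\mathbf u}(x-t_{2j+1}s_{2j+1}\mathbf u),
\end{align*}
and in both cases
\[
\varphi_i(x)=t_i^{-1}\Phi_i(t_ix),\qquad k_i=\kappa t_i,\qquad w_i=2k_is_i.
\]
The function $\varphi_i$ is supported in $Q_i$, and
\begin{equation}\label{eq:derivatives}
|\partial^\alpha\varphi_i|\leq C_\alpha t_i^{-1}(t_iV)^{|\alpha|}\leq C_\alpha t_i^{-1}q^{4|\alpha|}.
\end{equation}
In particular, $|\nabla^2\varphi_i|\leq Ck_i/q$ and $|\nabla\varphi_i|\leq CV=o(w_i)$. Also, $q^7/r\leq k_i\leq q^8/r$ and $k_{i+1}\leq k_i/L$.

Choose a smooth non-decreasing function $k$ on $(0,1)$ that equals $k_i$ on $[\frac1{2i+1},\frac1{2i}]$ for all $i\geq2j_0$, and equals $1/(2\sqrt{1-s^2})$ for $s\geq1/2$. Between consecutive annuli we use rescalings of one fixed transition function. Finally, let
\[
\gamma_0(x)=\int_0^{|x|}2sk(s)\de s\qquad\text{and}\qquad\gamma=\gamma_0+\sum_{i\geq2j_0}\varphi_i.
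\]
Both $k_i$ and the right-hand side of \eqref{eq:derivatives} decay faster than any power of $i$, so $\gamma$ is $\mathcal C^\infty$, with all derivatives vanishing at the origin. Since $\nabla^2\gamma_0\geq2k(|x|)\,{\rm Id}$, the Hessian of $\gamma$ is positive definite for $x\neq0$, and it remains so if some of the $\varphi_i$ are omitted. On $\mathcal A_i$ we have $\gamma_0(x)=k_i|x|^2+{\rm const}$, whence
\begin{equation}\label{eq:slope}
|\nabla(\gamma_0+s\varphi_i)-w_i\mathbf u|\leq w_i/8\quad\text{on }Q_i,\qquad0\leq s\leq1.
\end{equation}

Let $\varrho$ be the half-turn in the plane of the first two coordinates.

\begin{defn}[Corrugated body]
A convex body $\Omega$, whose projection on the $y$-axis is $[0,y_1]$, is \emph{corrugated} if, for some $\delta>0$, the set $\Omega\cap\{y<\delta\}$ equals $\{\gamma(x)\leq y<\delta\}$ and the set $\Omega\cap\{y>y_1-\delta\}$ is invariant under $\varrho$.
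\end{defn}

\begin{rem}\label{Smooth}
For $|x|\geq1/2$, the graph of $\gamma$ lies on a unit sphere. Closing it with the upper half of that sphere, we obtain a corrugated body with $\mathcal C^\infty$ boundary and positive curvature except at the origin.
\end{rem}

For the rest of the section, we fix a corrugated body $\Omega$ and a large level $j$, and we assume that an $(\Omega,r,\psi)$-balanced set exists, with $1\leq\psi\leq\sqrt L$. Let $X$, $\sigma$ and $\lambda$ be given by Proposition~\ref{Spectral}. All the implied constants are independent of $j$ and $\psi$.

Fix $\beta\in\mathcal C_c^\infty((1/2,4))$, with values in $[0,1]$ and equal to $1$ on $[1,2]$, and put
\[
m(\zeta)=\beta(|\zeta|/\lambda)\,\one_{\{|\xi|\leq q^{10}\eta/r\}},\qquad\mathcal R=\{\lambda/2<|\zeta|<4\lambda,\ |\xi|\leq2q^{10}\eta/r\}.
\]
We call a function on $\mathcal R$ \emph{negligible} if it is $O_N(r^nq^{-N})$ for every $N$. For instance, a function bounded by $r^{n-1+o(1)}$ is negligible. By rotation invariance,
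\begin{equation}\label{eq:region}
\sigma(\mathcal R)\leq CL(q^{10}/r)^n,
\end{equation}
so a negligible function, extended by zero, has norm $O_N(r^{n/2}q^{-N})$ in $L^2(\sigma)$ for every $N$. For a random variable $Y$ and a number $B$, we write
\[
Y\preceq B\qquad\text{if}\qquad\big\|(|Y|-B)_+\big\|_{L^2(\mathbb P)}=O(r^{n/2}q^{-3/2}).
\]
This relation depends only on the law of $Y$, and it survives perturbations of $Y$ of norm $O(r^{n/2}q^{-3/2})$.

A function $H(x,\eta)$ is \emph{admissible} if it vanishes for $|x|>r$ and satisfies
\[
|\partial_x^\alpha H|+|\partial_x^\alpha\partial_\eta H|\leq C_\alpha(q^4/r)^{|\alpha|}\qquad\text{for }0<\eta\leq4R.
\]
For such a function we define
\[
G_H(\xi,\eta)=\int_{\R^n}\ee(-\xi\cdot x-\eta\kappa|x|^2)H(x,\eta)\de x\qquad\text{and}\qquad Y(H)=X(mG_H).
\]
The main example is $H=h(\eta,\phi(x))$, where $h(\eta,u)=\int_0^u\ee(-\eta y)\de y$. Then $G_H$ is the Fourier transform of the signed indicator of the layer between the graphs of $\kappa|x|^2$ and $\kappa|x|^2+\phi(x)$, and we write $Y[\phi]$ for $Y(H)$. Note that $Y[\phi]$ is additive over functions $\phi$ with disjoint supports.

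\begin{lemma}\label{Paraboloid}
Let $H$ be admissible.
\begin{enumerate}
\item[(a)] For a dimensional constant $c_d>0$,
\[
\E|Y(H)|^2=c_d\int\beta(|\zeta|/\lambda)^2\,|\zeta|^{-n}\,\|H(\cdot,|\zeta|)\|_{L^2(\R^n)}^2\de\sigma(\zeta)+O(r^nq^{-4}).
\]
\item[(b)] Let $H'(x,\eta)=H(\rho(x-a),\eta)$, with $\rho\in{\rm SO}(n)$ and $|a|\leq2r$, and suppose that $H'$ is admissible. If $Y(H)\preceq B$, then $Y(H')\preceq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sizes}, each derivative in $x$ of $\ee(-\eta\kappa|x|^2)H(x,\eta)$ costs at most a factor $Cq^8/r$. Therefore
\begin{equation}\label{eq:G}
|G_H|\leq C_Nr^n(1+r|\xi|/q^8)^{-N}\qquad\text{and}\qquad|\nabla G_H|\leq Cr^{n+1}.
\end{equation}

For (a), we average $|mG_H|^2$ over a sphere $|\zeta|=s$, using $\xi$ as a coordinate. On the support of $m$ we have $\eta=s+O(r^{-2+o(1)})$, and the normalized surface measure is $c_ds^{-n}(1+O(r^{-1}))\de\xi$. By \eqref{eq:G}, replacing $\eta$ with $s$ changes $G_H$ by a negligible amount. The range of $\xi$ contains the ball of radius $q^9/r$, so by \eqref{eq:G} we may extend the integral to $\R^n$. In total, the average changes by $O_N(r^nq^{-N})$. Plancherel's theorem in $\xi$, followed by integration with respect to $\sigma$, gives (a).

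For (b), a rotation $\rho$ acts on $G_H$ as a rotation about the vertical axis, which preserves $m$. By Proposition~\ref{Spectral}(i), we may then suppose that $\rho$ is the identity. In this case,
\[
G_{H'}(\xi,\eta)=\ee(-\xi\cdot a-\eta\kappa|a|^2)\,G_H(\xi+2\kappa\eta a,\eta).
\]
Let $S\in{\rm SO}(d)$ be the exponential of the skew-symmetric map $(\xi,\eta)\mapsto2\kappa(\eta a,-a\cdot\xi)$, which has norm at most $4q^8/r$. On $\mathcal R$ we have
\[
S\zeta=(\xi+2\kappa\eta a,\eta)+O(r^{-2+o(1)}).
\]
Moreover, $m(S\zeta)-m(\zeta)$ vanishes unless $\zeta\in\mathcal R$ and $|\xi|\geq q^9/r$. By the two bounds in \eqref{eq:G}, the function
\[
(mG_{H'})(\zeta)-\ee(-\xi\cdot a-\eta\kappa|a|^2)\,(mG_H)(S\zeta)
\]
is negligible, and it vanishes outside $\mathcal R$. We conclude by Proposition~\ref{Spectral}(i).
\end{proof}

The next proposition shows that the corrugation of a single annulus inherits the discrepancy bound of the whole body.

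\begin{prop}\label{Isolation}
For $i\in\{2j,2j+1\}$, we have $Y[\Phi_i]\preceq C\psi\,t_i^{n/2}$.
\end{prop}

\begin{proof}
Write $t=t_i$. Fix $i_0=i_0(\Omega)$ so large that the graph of $\gamma$ over $|x|\leq1/i_0$ lies in $\partial\Omega$. Let $\Omega^0$ be the convex body obtained from $\Omega$ by omitting the terms $\varphi_\iota$ with $\iota\geq i_0$. Then
\[
\widehat\one_{t\Omega^0}-\widehat\one_{t\Omega}=\sum_{\iota\geq i_0}g_\iota,\qquad g_\iota(\xi,\eta)=t^d\int_0^1\!\!\int\varphi_\iota(x)\,\ee\big(-t\xi\cdot x-t\eta(\gamma_0+s\varphi_\iota)(x)\big)\de x\de s,
\]
and consequently
\begin{equation}\label{eq:difference}
\widehat\one_{t\varrho\Omega}-\widehat\one_{t\Omega}=\big(\widehat\one_{t\varrho\Omega^0}-\widehat\one_{t\Omega^0}\big)+\sum_{\iota\geq i_0}(g_\iota-g_\iota\circ\varrho).
\end{equation}
The bodies $\Omega^0$ and $\varrho\Omega^0$ coincide near their top and their bottom. By Lemma~\ref{Ends}, the first term on the right is $O(t^{d-2}\lambda^{-2})$ on $\mathcal R$, so it is negligible. The levels after $j$ are also negligible, since
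\[
\sum_{\iota>2j+1}|g_\iota|\leq Cr^d\sum_{\iota>2j+1}t_\iota^{-1}\leq CLr^{n-1}.
\]

\emph{Claim:} if $\iota\leq2j+1$, then $g_\iota$ is negligible on the part of $\mathcal R$ where $|\xi/\eta+w_\iota\mathbf u|\geq w_\iota/4$.

By \eqref{eq:slope}, the gradient of the phase has size at least $t\eta w_\iota/8$ there. By \eqref{eq:derivatives}, its derivatives of order $|\alpha|\geq2$ are $O(t\eta w_\iota q^{4(|\alpha|-1)})$, and each derivative of the amplitude costs a factor $Cq^4$. Integrating by parts $N$ times, we obtain
\[
|g_\iota|\leq C_N\,t^dt_\iota^{-1}\big(t\eta w_\iota/q^4\big)^{-N}.
\]
If $\iota$ belongs to level $j$, then $t^dt_\iota^{-1}\leq Lr^n$ and $t\eta w_\iota\geq q^6$. If $\iota$ belongs to an earlier level, then $k_\iota\geq r^{-1/2}$, and so $t\eta w_\iota/q^4\geq r^{1/3}$. In both cases the claim follows.

Now take $\omega\in\mathcal C_c^\infty(\R^n)$, equal to $1$ for $|x|\leq1/4$ and to $0$ for $|x|\geq1/2$, and set
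\[
m_i(\zeta)=\beta(|\zeta|/\lambda)\,\omega\Big(\frac\xi{w_i\eta}+\mathbf u\Big)\one_{\{\eta>0\}}.
\]
In the variables $(\xi/(\lambda w_i),\eta/\lambda)$, this function lies in a bounded subset of $\mathcal C_c^\infty$. Hence $\|\check m_i\|_{L^1}\leq C$. On its support we have $|\xi/\eta+w_i\mathbf u|\leq w_i/2$. Since consecutive slopes $w_\iota$ differ by a large factor and $\varrho$ reverses $\mathbf u$, the claim applies there to all the $O(j)$ remaining terms of \eqref{eq:difference} other than $g_i$. It also applies to $g_i$ wherever $m_i\neq m$. Thus
\[
m_i\big(\widehat\one_{t\varrho\Omega}-\widehat\one_{t\Omega}\big)-mg_i
\]
is negligible, and Proposition~\ref{Spectral}(ii) gives $X(mg_i)\preceq C\psi t^{n/2}$.

Finally, $t\gamma_0(x/t)=\kappa|x|^2+y_0$ on $t\mathcal A_i$ for some constant $y_0$. Hence $g_i=\ee(-\eta y_0)G_H$ with $H=h(\eta,\Phi_i)$, and $X(mg_i)$ has the same law as $Y[\Phi_i]$.
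\end{proof}

\section{Discrepancy of convex bodies}\label{Discrepancy}

We begin with the upper bound. Conditioning a jittered sample on a good event could bias it, and a bias repeated in every cell would accumulate on large sets. We prevent this by making the good event invariant under a common shift of all the points within their cells.

\begin{proof}[Proof of Theorem~\ref{Upper}]
Let $Q$ be a half-open dyadic cube of side $2^j$. A configuration in $Q$ is a family $U=(u_z)_{z\in Q\cap\Z^d}$ of elements of $\T^d$, which we identify with $[0,1)^d$. It represents the points $z+u_z$, and we put
\[
D(K;U)=\sum_z\one_K(z+u_z)-|K\cap Q|.
\]
For $w\in\T^d$, let $U+w=(u_z+w)_z$. For $j\geq1$ and a large constant $A$, we call $U$ \emph{good} if
\[
|D(K;U+w)|\leq A\,2^{jn/2}\sqrt j
\]
for all $w\in\T^d$ and all copies $K$ of $\Omega$ of ratio in $[1,2^j]$. The bad configurations form the projection of a Borel set, so they are measurable for every completed Borel probability.

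We construct probabilities $\pi_j$ on configurations that are invariant under $U\mapsto U+w$ and satisfy
\begin{equation}\label{eq:subgaussian}
\E\exp\Big(\sum_z\Big(f_z(u_z)-\int_{\T^d}f_z\Big)\Big)\leq\exp\Big(a_j\sum_z(\sup f_z-\inf f_z)^2\Big)
\end{equation}
for all bounded real Borel functions $f_z$, where $a_j=\frac18\prod_{i=1}^j(1-2^{-i})^{-1}<1$. For $j=0$ we take the uniform measure, and \eqref{eq:subgaussian} is Hoeffding's lemma. Given $\pi_{j-1}$, let $\pi'$ be the product of $2^d$ copies of it. This measure is invariant, and it satisfies \eqref{eq:subgaussian} with $a_{j-1}$.

\emph{Claim:} the set $\mathcal G$ of good configurations has $\pi'(\mathcal G)\geq1-2^{-j}$.

Let $\varepsilon=2^{-2dj}$. Split the pairs $(K,w)$, with $K$ meeting $Q$, into at most $2^{Cj}$ classes, in each of which the bodies are within Hausdorff distance $\varepsilon$ and the shifts are within distance $\varepsilon$. Fix a class and an element $(K_0,w_0)$ of it. The functions $u\mapsto\one_K(z+(u+w))$ of this class all agree, except when $z+(u+w_0)$ is within $2\varepsilon$ of $\partial K_0$ or of the boundary of the cell. So they lie between two Borel indicator functions $f_z^-\leq f_z^+$ with $\int(f_z^+-f_z^-)\leq C\varepsilon$. We may take $f_z^\pm$ constant, except for the $O(2^{jn})$ cells within distance $1$ of $\partial K_0$. By \eqref{eq:subgaussian}, each of the sums $\sum_zf_z^\pm(u_z)$ deviates from its mean by more than $\frac A22^{jn/2}\sqrt j$ with probability at most $2e^{-cA^2j}$. The means differ from $|K\cap Q|$ by $O(1)$, so a union bound proves the claim, with $A$ independent of $j$.

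Let $\pi_j$ be $\pi'$ conditioned on $\mathcal G$. Since $\mathcal G$ is invariant, so is $\pi_j$, and hence each $u_z$ is still uniform. Therefore the sum $W$ in the exponent on the left of \eqref{eq:subgaussian} has mean zero for both measures. As $e^W-1-W\geq0$, Bernoulli's inequality gives
\[
\E_{\pi_j}e^W=1+\E_{\pi_j}(e^W-1-W)\leq1+\frac{\E_{\pi'}e^W-1}{\pi'(\mathcal G)}\leq\big(\E_{\pi'}e^W\big)^{1/\pi'(\mathcal G)}.
\]
This proves \eqref{eq:subgaussian} for $\pi_j$.

By construction, $\pi_j$-almost every configuration is good in all the dyadic subcubes of side at least $2$. Place such a configuration on $[-2^{j-1},2^{j-1})^d$. A copy $K$ of ratio $t\in(2^{i-1},2^i]$, $i\geq1$, meets $O(1)$ dyadic cubes of side $2^i$. So, for all large $j$, its discrepancy is at most $Ct^{n/2}\sqrt{\log2t}$. Along a subsequence of $j$ the point of each cell converges, and we let $\PP$ be the set of the limits. The bound passes to $\PP$ by enclosing $K$ between slightly smaller and slightly larger copies. For $t=1$ it is trivial.
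\end{proof}

We now prove the lower bound, in a form that covers all corrugated bodies.

\begin{prop}\label{Main}
Let $\Omega$ be a corrugated body, let $j$ be large, and let $L=2^j$ and $r=e^L$. If an $(\Omega,r,\psi)$-balanced set exists, then $\psi^2\geq cLj^{-3d}$.
\end{prop}

\begin{proof}
We may suppose $\psi\leq\sqrt L$, and we use the notation of Section~\ref{Sets}. For $1\leq\mu\leq M$ and $s\in\R$, let
\[
Y_\mu(s)=Y\Big[\chi\Big(\frac{x-x_\mu}\ell\Big)\sin2\pi\big(v_\mu\cdot(x-x_\mu)-s\big)\Big].
\]

First, we show that a short translation of a patch only changes its phase. If $|a|\leq q/V=\ell q^{-2}$ and $s=v_\mu\cdot a$, the function in square brackets differs from $\phi_{v_\mu}(x-x_\mu-a)$ by $O(q^{-2})$. Since $h(\eta,\cdot)$ is $1$-Lipschitz, Lemma~\ref{Paraboloid}(a) gives
\begin{equation}\label{eq:freeze}
\big\|Y[\phi_{v_\mu}(\cdot-x_\mu-a)]-Y_\mu(v_\mu\cdot a)\big\|_{L^2(\mathbb P)}\leq L^Cr^{n/2}q^{-2}.
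\end{equation}

Every patch is the image of $\Phi_{2j+1}$ under a rigid motion of $\R^n$. Hence Proposition~\ref{Isolation}, Lemma~\ref{Paraboloid}(b) and \eqref{eq:freeze} with $a=sv_\mu/V^2$ give, uniformly in $\mu$ and $s\in[0,1]$,
\begin{equation}\label{eq:single}
Y_\mu(s)\preceq B,\qquad\text{where}\quad B=C\psi(r/L)^{n/2}.
\end{equation}
Next, we translate $\Phi_{2j}$ by $a=l\mathbf u/V$, for which $v_\mu\cdot a=lb_\mu/q$. The same three facts and the additivity of $Y[\cdot]$ give, uniformly in $0\leq l<q$,
\begin{equation}\label{eq:all}
\sum_{\mu=1}^MY_\mu(lb_\mu/q)\preceq C\psi r^{n/2}.
\end{equation}

We now expand in harmonics. For $0\leq u\leq1$ and $0<\eta\leq4R$, we have
\[
h(\eta,u\sin2\pi\theta)=\sum_{k\in\Z}h_k(\eta,u)\ee(k\theta),\qquad|h_k|\leq Ce^{-|k|},\qquad|h_1(\eta,u)|=u/2+O(u^2).
\]
The first bound holds because the left-hand side is entire in $\theta$ and bounded on $|{\rm Im}\,\theta|\leq1$, and the second because $h(\eta,u)=u+O(u^2)$. Accordingly, $Y_\mu(s)=\sum_kY_{\mu,k}\ee(-ks)$, where
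\[
Y_{\mu,k}=Y\Big(h_k\Big(\eta,\chi\Big(\frac{x-x_\mu}\ell\Big)\Big)\ee\big(kv_\mu\cdot(x-x_\mu)\big)\Big).
\]

The function $\chi$ takes small positive values on sets of positive measure, so $\int|h_1(\eta,\chi(x))|^2\de x\geq c$ uniformly in $\eta$. By Lemma~\ref{Paraboloid}(a) and Proposition~\ref{Spectral}(iii), it follows that $\E|Y_{\mu,1}|^2\geq c\,\ell^n/j$. On the other hand, $Y_{\mu,1}=\int_0^1Y_\mu(s)\ee(s)\de s$, so \eqref{eq:single} and Minkowski's inequality give $Y_{\mu,1}\preceq B$. As $r^nq^{-3}=o(\ell^n/j)$, we deduce that
\begin{equation}\label{eq:energy}
\E\min(|Y_{\mu,1}|,B)^2\geq c\,\ell^n/j.
\end{equation}

Let $F_\mu(s)=\sum_{|k|\leq L}Y_{\mu,k}\ee(-ks)$. The omitted harmonics contribute $O(r^ne^{-L})=O(r^{n-1})$ to the corresponding function $G_H$, which is negligible. Hence \eqref{eq:all} holds with $F_\mu$ in place of $Y_\mu$. Summing the squared excesses over the $q$ values of $l$, we obtain
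\begin{equation}\label{eq:max}
\E\max_{0\leq l<q}\Big|\sum_\mu F_\mu(lb_\mu/q)\Big|^2\leq C\psi^2r^n+O(r^nq^{-2})\leq C\psi^2r^n.
\end{equation}

Finally, we apply Lemma~\ref{Moments} at each point of the probability space and take expectations. By \eqref{eq:energy} and \eqref{eq:max},
\[
c\,\frac{M\ell^n}j\leq C\psi^2r^n\Big(\frac p{L^n}+\frac1p\Big)\leq\frac{C\psi^2r^n}p,
\]
since $p^2\leq L^n$. By \eqref{eq:parameters}, we have $M\ell^n=r^nj^{-3n}$ and $p\geq cLj^{-2}$. Therefore $\psi^2\geq cLj^{-3n-3}=cLj^{-3d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lower}]
Let $\Omega$ be the body of Remark~\ref{Smooth}, and write $r_j=e^{2^j}$. Given a large $r$, choose $j$ with $r_j\leq r<r_{j+1}$. If $\psi=\max(1,\D_\infty(\Omega;\PP,r))$ is finite, then $\PP$ is $(\Omega,r_j,\psi)$-balanced. Since $2^j\geq\frac12\log r$ and $j\leq2\log\log r$, Proposition~\ref{Main} gives \eqref{eq:lower}.
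\end{proof}

It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary~\ref{Typical}]
By Theorem~\ref{Upper}, condition 2 implies condition 1 for every convex body. For the converse, put $\psi_j=2^{j/2}j^{-2d}$. For large $j$, let $\mathcal U_j$ be the set of the convex bodies $\Omega$ for which no $(\Omega,r_j,\psi_j)$-balanced set exists. This set is invariant under rigid motions, and it is open by Remark~\ref{Compact}. By Proposition~\ref{Main}, each corrugated body lies in $\mathcal U_j$ for all large $j$.

We check that the bodies congruent to corrugated ones are dense. Given a convex body $K$ and a small $\varepsilon>0$, move $K$ so that one of its diameters joins $(0,\varepsilon)$ to a point $(0,y_1-\varepsilon)$ above it. Then $K\subset\{\varepsilon\leq y\leq y_1-\varepsilon\}$. Let $\Omega$ be the convex hull of $K$, of the ball of radius $\varepsilon$ about $(0,y_1-\varepsilon)$, and of a cap $\{\gamma(x)\leq y\leq\delta\}$ of diameter at most $\varepsilon$. Then $\Omega$ is within $2\varepsilon$ of $K$. In directions close to the upward and downward vertical, its support function is that of the ball and of the cap, respectively. So $\Omega$ coincides with these sets near its top and its bottom, and it is corrugated.

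It follows that $\bigcap_J\bigcup_{j\geq J}\mathcal U_j$ is residual, and it contains the body of Theorem~\ref{Lower}. If condition 1 holds for $\Omega$ with some $a<1/2$, then $\D_\infty(\Omega;\PP,r_j)\leq C(1+2^{aj})\leq\psi_j$ for all large $j$. Hence $\Omega$ does not belong to this residual set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Torus}]
Apply Theorem~\ref{Lower} with $r=N^{1/d}$ to the point set $r(\PP_N+\Z^d)$, and set $\delta=t/r$.
\end{proof}

\section{Appendix}

We prove the decay estimate used in Proposition~\ref{Isolation}.

\begin{lemma}\label{Ends}
Let $K$ and $K'$ be convex bodies whose projection on the $y$-axis is $[0,y_1]$, and suppose that they coincide outside the slab $\{\delta\leq y\leq y_1-\delta\}$ for some $\delta\in(0,y_1/2)$. Then
\[
|\widehat\one_K(\zeta)-\widehat\one_{K'}(\zeta)|\leq C|\zeta|^{-2}
\]
for all $\zeta$ in some open cone around the positive $\eta$-axis.
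\end{lemma}

\begin{proof}
For a unit vector $\theta$, let $f_K(s)$ be the $n$-dimensional volume of $K\cap\{z\cdot\theta=s\}$. If $\theta$ is close enough to the vertical, then $f_K=f_{K'}$ outside $[\delta/2,y_1-\delta/2]$, and both functions are positive on $[\delta/8,y_1-\delta/8]$. By the Brunn--Minkowski inequality, their $n$-th roots are concave on the latter interval. So, on $[\delta/4,y_1-\delta/4]$, both functions are Lipschitz with derivative of bounded variation, uniformly in $\theta$. Thus $(f_K-f_{K'})''$ is a measure of uniformly bounded mass. Since $\widehat\one_K(s\theta)-\widehat\one_{K'}(s\theta)$ is the Fourier transform of $f_K-f_{K'}$ at $s$, the lemma follows.
\end{proof}

\begin{thebibliography}{BEGLM26}

\bibitem[ARS99]{ARS99} N.~Alon, L.~R\'onyai, and T.~Szab\'o. Norm-graphs: variations and applications. \emph{J. Combin. Theory Ser. B}, 76:280--290, 1999.

\bibitem[Bec87]{Beck87} J.~Beck. Irregularities of distribution. I. \emph{Acta Math.}, 159:1--49, 1987.

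\bibitem[BC87]{BC87} J.~Beck and W.~W.~L. Chen. \emph{Irregularities of distribution}. Cambridge Tracts in Mathematics 89, Cambridge University Press, 1987.

\bibitem[BC90]{BC90} J.~Beck and W.~W.~L. Chen. Note on irregularities of distribution. II. \emph{Proc. London Math. Soc. (3)}, 61:251--272, 1990.

\bibitem[BEGLM26]{BEGLM26} C.~Beltr\'an, U.~Etayo, G.~Gigante, P.~R. L\'opez-G\'omez, and R.~W. Matzke. Discrepancy of determinantal point processes on compact, connected two-point homogeneous spaces. arXiv:2605.22295, 2026.

\bibitem[BG24]{BG24} T.~Beretti and L.~Gennaioli. Fourier transform of BV functions and applications. arXiv preprint, 2024.

\bibitem[Cas56]{Cas56} J.~W.~S. Cassels. On the sums of powers of complex numbers. \emph{Acta Math. Acad. Sci. Hungar.}, 7:283--289, 1956.

\bibitem[Erd64]{Erd64} P.~Erd\H os. Problems and results on diophantine approximations. \emph{Compositio Math.}, 16:52--65, 1964.

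\bibitem[Har16]{Har16} G.~H. Hardy. On Dirichlet's divisor problem. \emph{Proc. London Math. Soc. (2)}, 15:1--25, 1916.

\bibitem[Mat95]{Mat95} J.~Matou\v sek. Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.}, 13:593--601, 1995.

\bibitem[Mat97]{Mat97} J.~Matou\v sek. On discrepancy bounds via dual shatter function. \emph{Mathematika}, 44:42--49, 1997.

\bibitem[Mon94]{Mon94} H.~L. Montgomery. \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}. CBMS Regional Conference Series in Mathematics 84, American Mathematical Society, 1994.

\bibitem[Rud60]{Rud60} W.~Rudin. Trigonometric series with gaps. \emph{J. Math. Mech.}, 9:203--227, 1960.

\bibitem[Sch69]{Sch69} W.~M. Schmidt. Irregularities of distribution. IV. \emph{Invent. Math.}, 7:55--82, 1969.

\bibitem[Smi26]{Smi26} G.~Smirnov. Optimal discrepancy for triangles. arXiv:2610.00375, 2026.

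\end{thebibliography}

\end{document}
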